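\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hypothesis}{Hypothesis H}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\h}{\hat{h}}
\newcommand{\Kbar}{\overline{K}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\def\ge{\geqslant}
\def\le{\leqslant}

\begin{document}
\title{Counting the irreducible factors of elliptic divisibility sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11G05, 11G50, 11A41}
\keywords{Canonical height, divisibility sequence, elliptic surface,
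Galois orbit, Hypothesis H, prime, torsion value}

\begin{abstract}
The product of the first $X$ terms of an elliptic divisibility sequence
over $\QQ(t)$ has degree of order $X^3$. It is shown to have only
$O(X(\log X)^{4/3})$ distinct irreducible factors whenever the curve is
non-isotrivial and semistable, which is best possible apart from the
logarithm. More generally, consider a section of an elliptic surface over
a number field which has infinite order on some multiplicative fibre. The
parameters at which it acquires order $n$ have degree $n^{2-o(1)}$ for
almost all $n$, and degree at least $n^{3/2-o(1)}$ for all $n$. Over the
rational numbers, the uniform primality conjecture is shown to contradict
Schinzel's Hypothesis~H.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The Mersenne problem becomes easy when the base $2$ is replaced by an
indeterminate. Cyclotomic polynomials are irreducible, so each term after
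the first in the sequence
\begin{equation}\label{eq:cyclo}
\left(\frac{t^n-1}{t-1}\right)_{n\ge1}
\end{equation}
brings in exactly one new irreducible factor, and every term of prime
index is irreducible in $\QQ[t]$.

Now let $E$ be an elliptic curve in minimal form over $\QQ$ or $\QQ(t)$,
and let $P$ be a rational point of infinite order. Writing
$$x(nP)=\frac{A_n}{B_n^2}$$
in lowest terms, over $\ZZ$ or $\QQ[t]$, defines the \emph{elliptic
divisibility sequence} $(B_n)_{n\ge1}$. Over $\QQ(t)$ the degree of $B_n$
grows like $n^2$, and all but finitely many terms have a \emph{primitive}
irreducible factor, that is, one dividing no earlier term
\cite{eims,imsss}. The aim of this paper is to show that there are usually
very few of these, so that $(B_n)$ behaves almost as \eqref{eq:cyclo}
does.

\subsection{Background}

Einsiedler, Everest and Ward \cite{eew} conjectured that an elliptic
divisibility sequence over $\QQ$ has only finitely many prime terms. This
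is known when $P$ is \emph{magnified}, meaning that it is the image of a
rational point under a non-trivial isogeny \cite{ems,mahe}. The
\emph{uniform primality conjecture} of Everest, Ingram, Mah\'e and Stevens
\cite{eims} asserts that the number of primes $B_n/B_1$ is bounded by an
absolute constant. They proved it for magnified points, subject to Lang's
height conjecture. They also found that over $\QQ(t)$ the picture is quite
different.

\begin{example}[\cite{eims}]\label{two}
For $i=2$ and $i=3$, let $P=[0,0]$ on the curve
$$E:y^2+xy+(t+1)t^iy=x^3+t^ix^2.$$
In both cases $B_p$ is irreducible for each prime $p$ with $5\le p\le199$.
\end{example}

For constant curves, Serre's open image theorem can be used to explain
such behaviour. Ingram, Mah\'e, Silverman, Stange and Streng \cite{imsss}
obtained infinitely many irreducible terms in that setting, under suitable
hypotheses, and pointed out the difficulty of the non-isotrivial case.
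There the roots of $B_n$ give torsion points on many different elliptic
curves, and no single Galois representation controls them.

The same roots appear in the work of Masser and Zannier \cite{mz} on
unlikely intersections, where a lower bound for their degrees is an
essential ingredient. Such bounds come from estimates for torsion on an
individual curve of bounded height \cite{masser,david,schmidt}. The best
of these, due to David \cite{david}, shows that a primitive factor of
$B_n$ has degree $\gg n/\log n$. This allows $B_n$ to have as many as
$n\log n$ factors. Curves with complex multiplication show that the
exponent of $n$ cannot be raised by using bounded height alone.

\subsection{Main Results}\label{results}

Here is the main result for sequences over $\QQ(t)$. Fibres are counted
over $\overline{\QQ}$ and include the one at infinity. Implied constants
depend on the curve and the point.

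\begin{theorem}\label{mainQt}
Let $E/\QQ(t)$ be a non-isotrivial elliptic curve in minimal form with at
most two additive fibres, and let $(B_n)$ be generated by any point of
infinite order.
\begin{itemize}
\item[(i)] For $X\ge2$, the product $B_1B_2\cdots B_X$ has
$O(X(\log X)^{4/3})$ distinct irreducible factors.
\item[(ii)] For all but $O(X/(\log X)^2)$ of the indices $n\le X$, every
primitive irreducible factor of $B_n$ has degree at least
$n^2/(\log n)^3$.
\item[(iii)] For all $n\ge2$, every primitive irreducible factor of $B_n$
has degree $\gg n^{3/2}/(\log n)^2$.
\end{itemize}
\end{theorem}

The number in (i) is at least $X-O(1)$, and $\deg B_n\ll n^2$, so the
count in (i) and the degree in (ii) are sharp up to logarithms. The
exceptional set in (ii) is thinner than the set of primes. Hence $B_p/B_1$
has $O((\log p)^3)$ distinct irreducible factors for almost all primes
$p$. The theorem covers every semistable non-isotrivial curve, and both
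curves of Example~\ref{two}.

Theorem~\ref{mainQt} follows from a counting theorem which holds over any
base. Let $C$ be a smooth projective geometrically connected curve over a
number field $K$, let $E/K(C)$ be an elliptic curve, and let
$P\in E(K(C))$ have infinite order. A point $t\in C(\Kbar)$ is a
\emph{torsion value of order $n$} if $E$ has good reduction at $t$ and the
specialization $P_t$ has exact order $n$. Its \emph{degree} is $[K(t):K]$.

\begin{definition}\label{free}
Let $t_0$ be a pole of the $j$-invariant of $E$. Over a finite extension
$\Kbar((s))$ of the completion at $t_0$, the curve $E$ is a Tate curve
$\mathbb G_m/q^{\ZZ}$, and some non-zero multiple of $P$ is represented by
a unit $u\in\Kbar[[s]]$. The point $P$ is \emph{free} if there is a pole
$t_0$ for which $u(0)$ is not a root of unity.
\end{definition}

At a multiplicative fibre the condition says that $P$ has infinite order
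in the fibre of the N\'eron model. It is easy to check, and is often
automatic (Proposition~\ref{criterion}). Nothing is assumed about the
reduction of the surface at the primes of $K$.

\begin{theorem}\label{count}
Suppose that $P$ is free. For all real $N\ge1$ and $d\ge2$, the number of
torsion values of order at least $N$ and degree at most $d$ is
$$\ll\left(\frac dN\right)^3(\log d)^4.$$
\end{theorem}

One consequence is that there are $O(d^{3/2}(\log d)^2)$ torsion values of
degree at most $d$, and the exponent $3/2$ is best possible (see
Theorem~\ref{orbits}).

The last result concerns the rational case. It is conditional and much
more elementary. It shows that irreducible terms over $\QQ(t)$ are an
obstacle to uniformity over $\QQ$.

\begin{theorem}\label{mainQ}
Assume Schinzel's Hypothesis~H. Then the uniform primality conjecture is
false, even for integral points on congruent number curves. Moreover, for
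magnified points there is no uniform bound on the index of a prime term
$B_n/B_1$.
\end{theorem}

The second assertion gives a conditional negative answer to the question
raised in the introduction of \cite{eims}. The conjecture of \cite{eew},
which concerns one sequence at a time, is not affected. Over $\QQ(t)$, the
logarithms lost in Theorem~\ref{count} prevent the method from proving
that any term is irreducible, so the following is not settled here.

\medskip
\noindent\textbf{Question} In Example~\ref{two}, is $B_p$ irreducible for
all large primes $p$?
\medskip

Theorem~\ref{count} is proved in section~\ref{counting}. Its consequences,
including Theorem~\ref{mainQt}, are derived in section~\ref{FFcase}, and
Theorem~\ref{mainQ} is proved in section~\ref{Ratcase}.

\section{The Counting Theorem}\label{counting}

\subsection{Notation}\label{notation}
These symbols are used in what follows.
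\medskip

$\begin{array}{cl}
v & \textrm{ a place of $K$, with $|\cdot|_v$ extending a standard absolute value of $\QQ$;}\\[3pt]
n_v & \textrm{ the weight $[K_v:\QQ_v]/[K:\QQ]$;}\\[3pt]
\CC_v & \textrm{ the completion of an algebraic closure of $K_v$;}\\[3pt]
h,\ \h & \textrm{ the absolute logarithmic height and the canonical height;}\\[3pt]
j & \textrm{ the $j$-invariant of $E$, a function on $C$;}\\[3pt]
\lambda_v(t) & \textrm{ the N\'eron local height of $P_t$, for $t\in C(\CC_v)$.}
\end{array}$
\medskip

Given $t\in C(\Kbar)$ and a function $\phi_v$ on $C(\CC_v)$ for each $v$,
put
$$\langle\phi\rangle_t=\frac1{[K(t):K]}\sum_vn_v\sum_{\sigma}\phi_v(\sigma t),$$
where $\sigma$ runs over the $K$-embeddings of $K(t)$ in $\CC_v$. Thus
$\langle\lambda\rangle_t=\h(P_t)$ when $P_t\ne O$, and this vanishes at
torsion values.

Local heights are normalized as in \cite[Chapter VI]{ataec}, so they do
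not depend on a Weierstrass equation. At a finite place of potentially
good reduction they are non-negative. In all other cases the curve is
$\CC_v^*/q^{\ZZ}$ with $|q|<1$. Represent a non-zero point by $u$ with
$|q|<|u|\le1$, and put $\ell=-\log|q|$ and $\beta=-\ell^{-1}\log|u|$. By
\cite[VI.3.4, VI.4.2]{ataec}, its local height is
\begin{equation}\label{tate}
\frac\ell2\left(\beta^2-\beta+\frac16\right)-\log|1-u|
-\sum_{m\ge1}\log|(1-q^mu)(1-q^m/u)|.
\end{equation}

Unless stated otherwise, constants depend only on $K$, $C$, $E$, $P$ and
choices made in terms of these. A curve with a free point is
non-isotrivial, so $\h(P)>0$. By Silverman's specialization theorem
\cite[III.11.1]{ataec}, the torsion values then have bounded height.

\subsection{Reduction to two estimates}\label{reduction}

Extending $K$, replacing $C$ by a finite cover, and replacing $P$ by a
non-zero multiple change orders and degrees by bounded factors. So in
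proving Theorem~\ref{count} it may be assumed that $E$ has split
multiplicative reduction at a point $t_0\in C(K)$, and that $P$ meets the
identity component $\mathbb G_m$ of that fibre at a point $u_0\in K^*$
which is not a root of unity. By Kronecker's theorem and the product
formula, there is a place $v_0$ with
$$|u_0|_{v_0}<1.$$
Fix $t_0$ and $v_0$ for the rest of this section.

Two opposing estimates will be compared. The first says that a torsion
point of large order, over a field of small degree, forces every conjugate
of the $j$-invariant to be small.

\begin{proposition}\label{shallow}
Let $E_0$ be an elliptic curve with invariant $j_0$ over a number field
$F$ of degree $D$, and suppose that $E_0(F)$ has a point of order $n\ge2$.
Then at every place $w$ of $F$,
$$\max\{1,\log|j_0|_w\}\ll\frac{D\,(h(j_0)+\log n)}{n},$$
with an absolute implied constant.
\end{proposition}

The second says that few torsion values have this property. It counts
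torsion values of all orders together, and this is the source of the
nearly quadratic bounds.

\begin{proposition}\label{deep}
For $Y\ge1$, let $\Sigma(Y)$ be the set of torsion values $t$ such that
$\log|j(\sigma t)|_{v_0}\le Y$ for every $K$-embedding
$\sigma:K(t)\to\CC_{v_0}$. Then
$$\#\Sigma(Y)\ll Y^3\log(2Y).$$
\end{proposition}

\begin{proof}[\sc Proof of Theorem~\ref{count}]
The finitely many torsion values of order $1$ are counted only when $N=1$,
and may be ignored. Let $t$ have order $n\ge\max\{2,N\}$ and degree at
most $d$. Since $h(j(t))$ is bounded, Proposition~\ref{shallow} gives
$$\max\{1,\log|j(\sigma t)|_{v_0}\}\ll\frac{d\log n}{n}$$
for all $\sigma$. In particular $n\ll d\log n$, so $\log n\ll\log d$.
Hence the left-hand side is at most $Y=cd(\log d)/N$, for a suitable
constant $c$. If there is any such $t$, then $Y\ge1$ and all of them lie
in $\Sigma(Y)$. As $\log(2Y)\ll\log d$, the theorem follows from
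Proposition~\ref{deep}.
\end{proof}

\subsection{Torsion and the size of the $j$-invariant}

Proposition~\ref{shallow} is a variant of the torsion estimates of David
\cite{david}, which already take the shape of the period lattice into
account. A short proof valid at all places is included. It uses the
Fourier averaging of Hindry and Silverman \cite{hs} and the smoothing
device of Elkies \cite[VI \S5]{lang}.

\begin{proof}[\sc Proof of Proposition~\ref{shallow}]
Let $Q$ be the point of order $n$. Let $\sigma$ run over the embeddings of
$F$ in $\CC_p$, for all places $p$ of $\QQ$, and let $\lambda_\sigma$ be
the corresponding local height. Then
\begin{equation}\label{zero}
\sum_\sigma\lambda_\sigma(bQ)=0\qquad(0<b<n).
\end{equation}
For each $\sigma$ we define a number $\ell_\sigma$ and a function
$f_\sigma$ on the curve. The function will be an absolutely convergent sum
of characters with non-negative coefficients.

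If $\sigma$ is finite and $|\sigma j_0|\le1$, put $\ell_\sigma=0$ and
$f_\sigma=0$. If $\sigma$ is finite and $|\sigma j_0|>1$, take
$\ell_\sigma=\log|\sigma j_0|$ and $\beta_\sigma$ as in \eqref{tate}, and
put
$$f_\sigma=\frac{\ell_\sigma}2\left(\beta_\sigma^2-\beta_\sigma+\frac16\right)
=\frac{\ell_\sigma}{4\pi^2}\sum_{m\ne0}\frac{e^{2\pi im\beta_\sigma}}{m^2}.$$
Note that $\beta_\sigma$ is a homomorphism to $\RR/\ZZ$. In both cases
$\lambda_\sigma\ge f_\sigma$ and $f_\sigma(O)=\ell_\sigma/12$.

If $\sigma$ is archimedean, write the curve as $\CC/(\ZZ+\ZZ\tau)$ with
$\tau$ in the standard fundamental domain. Put $y=\Im\tau\ge\sqrt3/2$,
$\ell_\sigma=2\pi y$ and $\beta_\sigma(z)=\Im(z)/y$. Then
$\ell_\sigma=\log^+|\sigma j_0|+O(1)$. The function $\lambda_\sigma$ has
mean zero and Laplacian $2\pi/y-2\pi\delta_0$, which determines its
Fourier series. Let $f_\sigma$ be its convolution with the radial Gaussian
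probability measure of second moment $y/n$. Then
$$f_\sigma(z)=\frac y{2\pi}\sum_{\omega\ne0}\frac1{|\omega|^2}
\exp\left(-\frac{\pi^2|\omega|^2}{ny}\right)e^{2\pi i\Im(\bar\omega z)/y},$$
where $\omega$ runs over $\ZZ+\ZZ\tau$. Since
$\lambda_\sigma(z)-\pi|z|^2/(2y)$ is superharmonic on $\CC$,
$$\lambda_\sigma\ge f_\sigma-\frac{\pi}{2n}.$$
In $f_\sigma(O)$, the terms with $\omega\in\ZZ$ contribute $O(y)$. For
$m\ne0$, those with $\omega\in\ZZ+m\tau$ contribute
$O(|m|^{-1}e^{-m^2/n})$. Hence $f_\sigma(O)\ll\ell_\sigma+\log n$. The
term $\omega=1$ is the character $e^{2\pi i\beta_\sigma}$, with
coefficient $\gg\ell_\sigma$.

Now fix an embedding $\rho$ with $\ell_\rho>0$, and use the weights
$$\theta_b=1+\cos(2\pi b\beta_\rho(Q)),\qquad 0\le\theta_b\le2.$$
For any $n$th root of unity $\zeta$, the sum
$\sum_{b=0}^{n-1}\theta_b\zeta^b$ is real and non-negative, and it is at
least $n/2$ when $\zeta=e^{2\pi i\beta_\rho(Q)}$. Therefore
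$\sum_{b=0}^{n-1}\theta_bf_\sigma(bQ)$ is non-negative for every $\sigma$,
and is $\gg n\ell_\rho$ for $\sigma=\rho$. On the other hand,
\eqref{zero} gives
$$\sum_\sigma\sum_{b=0}^{n-1}\theta_bf_\sigma(bQ)\le2\sum_\sigma f_\sigma(O)+\pi D
\ll D(h(j_0)+\log n).$$
So $n\ell_\rho\ll D(h(j_0)+\log n)$. Apply this to an archimedean
embedding, for which $\ell_\rho\ge\pi\sqrt3$, and, if $|j_0|_w>1$, to an
embedding inducing $w$.
\end{proof}

\subsection{An auxiliary function}

Fix an equation $y^2=x^3+Ax+B$ for $E$, with discriminant $\Delta$. Write
$K(C)=K(z,w)$, where $w$ has monic minimal polynomial
$\Phi(z,W)\in K[z][W]$ over $K(z)$. Choose a non-zero multiple $g\in K[z]$
of the discriminant of $\Phi$ such that $A$, $B$, $\Delta^{-1}$ and $x(P)$
all lie in $K[z,w,1/g]$. This is the coordinate ring $K[U]$ of an affine
open set $U\subset C$, on which the map $z$ is \'etale.

Two facts about adelically metrized line bundles are needed.

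\begin{itemize}
\item[(A)] (DeMarco and Mavraki \cite[Theorem 1.1 and \S4]{dm}.) There is
a $\QQ$-divisor $L$ on $C$ of degree $\h(P)$, supported outside $U$, with
the following property. If $M$ is a positive integer and $ML$ is integral,
the formulae
$$\|f(t)\|_v=|f(t)|_v\,e^{-M\lambda_v(t)}\qquad(t\in U(\CC_v))$$
extend to a continuous semipositive adelic metric on $\mathcal O(ML)$. The
arithmetic self-intersection $\overline L^2$ is zero. Semipositivity is
equivalent to subharmonicity of the local potentials, on the Berkovich
curve when $v$ is finite.
\item[(B)] (Zhang \cite[\S1]{zhang}.) Let $\overline{H}$ be an ample line
bundle on $C$ with a continuous semipositive adelic metric, and let
$\gamma<\overline{H}^2/(2\deg H)$. Then for some $M\ge1$ there is a
non-zero section $f$ of $H^{\otimes M}$ with
$\sum_vn_v\log\sup\|f\|_v\le-\gamma M$.
\end{itemize}

Following the variational principle of Szpiro, Ullmo and Zhang \cite{suz},
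the metric in (A) will be perturbed. The perturbation is placed close to
$t_0$, where the curvature decays only like a power of $\log|j|$.

\begin{lemma}\label{aux}
For every sufficiently large $Y$ there are an integer $M\ge1$, a non-zero
function $f\in K[U]$ and real numbers $b_v$, almost all zero, such that:
\begin{itemize}
\item[(I)] $f$ has at most $M\h(P)$ zeros in $U$, counted with multiplicity;
\item[(II)] $\sum_vn_vb_v\le-c_0MY^{-3}$, for a constant $c_0>0$;
\item[(III)] $\log|f(t)|_v\le b_v+M\lambda_v(t)$ for all $v$ and all
$t\in U(\CC_v)$, provided that $|j(t)|_v\le e^Y+1$ in the case $v=v_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Work at $v_0$. On a small disc about $t_0$, the Tate uniformization of
$(E_t,P_t)$ is given by analytic functions $q(t)$ and $u(t)$, where $q$
vanishes only at $t_0$ and $u(t_0)=u_0$. Put $\ell=-\log|q|$,
$\alpha=-\log|u|$ and $\alpha_0=\alpha(t_0)>0$. Shrink the disc so that
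$|q|<|u|<1$. By \eqref{tate}, on the punctured disc
$$\lambda_{v_0}=\frac{\alpha^2}{2\ell}+(\text{a harmonic function}).$$

Suppose that $v_0$ is archimedean, and use $-\log q$, whose real part is
$\ell$, as a local holomorphic coordinate. Both $\ell$ and $\alpha$ are
harmonic. The gradient $\nabla\alpha$ decays exponentially in $\ell$,
because $u$ is analytic and non-zero at $t_0$. The Laplacian of
$\lambda_{v_0}$ is therefore
\begin{equation}\label{density}
\frac{|\ell\,\nabla\alpha-\alpha\nabla\ell|^2}{\ell^3}
=\frac{\alpha_0^2+o(1)}{\ell^3}\qquad(\ell\to\infty).
\end{equation}
If $v_0$ is finite then $\alpha=\alpha_0$ on the disc, and $\lambda_{v_0}$
is a function of $\ell$ alone, with second derivative $\alpha_0^2/\ell^3$.
The Laplacian of a function of $\ell$ is carried by the segment of the
Berkovich disc leading to $t_0$, and its density with respect to $d\ell$
is a fixed positive multiple of the second derivative. So the right-hand
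side of \eqref{density} describes the curvature measure $\mu$ of
$\overline L$ at $v_0$ in both cases.

Fix a smooth function $\eta\ge0$, not identically zero, with support in
$(2,3)$. Put
$$\xi=\epsilon Y^{-1}\eta(\ell/Y)$$
on the disc, and $\xi=0$ elsewhere. The Laplacian of $\xi$ has density
$\epsilon Y^{-3}\eta''(\ell/Y)$. By \eqref{density}, a constant
$\epsilon>0$ can be chosen so that $\lambda_{v_0}+\xi$ is subharmonic on
the punctured disc for all large $Y$. Replacing $\lambda_{v_0}$ by
$\lambda_{v_0}+\xi$ in (A) thus gives a continuous semipositive adelic
metric $\overline L_\xi$, with curvature $\mu_\xi\ge0$ at $v_0$. By the
formula for a change of metric (see \cite{clt}),
$$\overline L_\xi^2=\overline L^2+n_{v_0}\int\xi\,d(\mu+\mu_\xi)
\ge n_{v_0}\int\xi\,d\mu
\gg\int_{2Y}^{3Y}\frac{\eta(\ell/Y)}{Y\ell^3}\,d\ell\gg Y^{-3}.$$

Apply (B) to an integral multiple of $\overline L_\xi$. This gives a
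section $f$ of some $\mathcal O(ML)$ for which the numbers
$b_v=\log\sup\|f\|_v$ satisfy (II). As $L$ is supported outside $U$, the
function $f$ lies in $K[U]$ and satisfies (I). Finally
$\log|j|=\ell+o(1)$ near $t_0$. So for large $Y$ the function $\xi$
vanishes wherever $|j|\le e^Y+1$, which gives (III).
\end{proof}

\subsection{Continuity of local heights}

Cauchy's inequality will be applied to $f$ on discs where $\lambda_v$
increases very little. The next lemma provides these discs uniformly in
$v$.

Let $S$ be a finite set of places containing the archimedean places and
those above $2$. Take it so large that $\Phi$ and $g$ have $S$-integral
coefficients, and that $A$, $B$, $\Delta^{-1}$, $x(P)$ and
$1/\Phi_W(z,w)$ are polynomials in $z$, $w$, $1/g$ with $S$-integral
coefficients; here $\Phi_W=\partial\Phi/\partial W$. For $t\in U(\CC_v)$
put
$$\Lambda_v(t)=\mathbf 1_S(v)+\log\max\{1,\ |z(t)|_v,\ |g(z(t))|_v^{-1}\},$$
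where $\mathbf 1_S$ is the indicator function of $S$. Each of the
functions just listed, and also $w$ and $j$, has absolute value at most
$e^{O(\Lambda_v(t))}$ at $t$. Since torsion values have bounded height,
\begin{equation}\label{bounded}
\langle\Lambda\rangle_t\ll1\quad\text{for all torsion values }t\in U(\Kbar).
\end{equation}

\begin{lemma}\label{flat}
There is a constant $c$ such that the following holds for all places $v$,
all $t\in U(\CC_v)$ and all integers $k\ge1$. The function $z$ maps a
neighbourhood $V\subset U(\CC_v)$ of $t$ isomorphically onto the open disc
with centre $z(t)$ and radius $e^{-ck\Lambda_v(t)}$, and for $t'\in V$,
$$\lambda_v(t')\le\lambda_v(t)+c\,4^{-k}\Lambda_v(t)
\quad\text{and}\quad|j(t')-j(t)|_v\le1.$$
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_v(t)$. No constant below depends on $v$, $t$ or
$k$. At archimedean places $\Lambda\ge1$, so numerical factors are
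absorbed by $e^{O(\Lambda)}$.

For a suitable $c_1$, the ratio $|g(z')/g(z(t))|$ lies between $1/2$ and
$2$ on the disc $|z'-z(t)|<e^{-c_1\Lambda}$, and equals $1$ if $v$ is
finite. Every point $t'$ above this disc therefore lies in $U$ and has
$\Lambda_v(t')\ll\Lambda$. After $c_1$ is increased, $w(t)$ extends to an
analytic root of $\Phi(z',W)$ on the disc. For archimedean $v$ this holds
because the covering is unramified. For finite $v$ it follows from
Hensel's lemma, since $|\Phi_W(z(t),w(t))|\ge e^{-O(\Lambda)}$.

Let $t'$ lie on this branch, and put $r=|z(t')-z(t)|$. By Schwarz's lemma,
the values of each of $A$, $B$, $\Delta$, $j$ and $x(P)$ at $t$ and $t'$
differ by at most $e^{O(\Lambda)}r$. Assume from now on that
$r<e^{-ck\Lambda}$ with $c$ large. The claim about $j$ follows. Also
$\log|\Delta(t')/\Delta(t)|$ is zero for finite $v$, and is $O(4^{-k})$
for archimedean $v$.

Lift the duplication map on $x$-coordinates to
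$$F_t(X,Z)=\bigl(X^4-2AX^2Z^2-8BXZ^3+A^2Z^4,\ 4Z(X^3+AXZ^2+BZ^3)\bigr),$$
with $A$ and $B$ evaluated at $t$. Put $\mathbf x_0(t)=(x(P_t),1)$ and
$\mathbf x_{i+1}(t)=F_t(\mathbf x_i(t))$. With the maximum norm,
\cite[Proposition 3.1]{dm} states that
$$\lambda_v(t)=\frac12G(t)-\frac1{12}\log|\Delta(t)|,\qquad
G(t)=\lim_{i\to\infty}4^{-i}\log\|\mathbf x_i(t)\|.$$
The ideal of $\ZZ[\frac12,A,B,X,Z]$ generated by the two components of $F$
contains $\Delta X^7$ and $\Delta Z^7$. Hence
\begin{equation}\label{quartic}
\log\|F_{t'}(\mathbf x)\|=4\log\|\mathbf x\|+O(\Lambda)\qquad(\mathbf x\ne0),
\end{equation}
and summing a geometric series gives
\begin{equation}\label{tail}
G(t')=4^{-k}\log\|\mathbf x_k(t')\|+O(4^{-k}\Lambda).
\end{equation}
Both estimates apply in particular to $t'=t$.

Put $\delta_i=\|\mathbf x_i(t')-\mathbf x_i(t)\|/\|\mathbf x_i(t)\|$. If
$\delta_i\le1$, then
$$\|\mathbf x_{i+1}(t')-\mathbf x_{i+1}(t)\|
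\le e^{O(\Lambda)}\max\{\delta_i,r\}\,\|\mathbf x_i(t)\|^4.$$
By \eqref{quartic}, there is thus a constant $c_2\ge0$ with
$\delta_0\le e^{c_2\Lambda}r$, and with
$\delta_{i+1}\le e^{c_2\Lambda}\max\{\delta_i,r\}$ whenever
$\delta_i\le1$. If $c\ge2c_2$, induction gives
$\delta_i\le e^{(i+1)c_2\Lambda}r\le1$ for all $i\le k$. So
$\|\mathbf x_k(t')\|\le e^{\Lambda}\|\mathbf x_k(t)\|$, and \eqref{tail}
yields $G(t')\le G(t)+O(4^{-k}\Lambda)$. Increasing $c$ if necessary
completes the proof.
\end{proof}

\subsection{Counting zeros}

It remains to show that the auxiliary function vanishes to high order on
$\Sigma(Y)$. The outcome is a quantitative equidistribution statement, of
the kind proved by Favre and Rivera-Letelier \cite{frl} for H\"older
continuous potentials on the projective line. The potential here is not
H\"older continuous at $t_0$.

\begin{proof}[\sc Proof of Proposition~\ref{deep}]
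The sets $\Sigma(Y)$ increase with $Y$, so assume that $Y$ is large. The
finitely many points outside $U$ may be discarded. Take $M$, $f$ and $b_v$
from Lemma~\ref{aux}. Let $t\in\Sigma(Y)$, and expand $f$ at $t$ as
$$f=a\,(z-z(t))^m+\cdots,\qquad a\in K(t)^*,\quad m\ge0.$$

Let $k\ge1$. For each $v$ and each $\sigma:K(t)\to\CC_v$, apply
Lemma~\ref{flat} at $\sigma t$. If $v=v_0$, then $|j|\le e^Y+1$ on the
resulting neighbourhood $V$. So in every case (III) shows that
$$\log|f|_v\le b_v+M\lambda_v(\sigma t)+cM4^{-k}\Lambda_v(\sigma t)
\quad\text{on }V.$$
By Cauchy's inequality,
$$\log|\sigma a|_v\le b_v+M\lambda_v(\sigma t)+c\,(M4^{-k}+mk)\Lambda_v(\sigma t).$$
Now average over $\sigma$ and sum over $v$ with the weights $n_v$. The
left-hand side gives zero by the product formula, and
$\langle\lambda\rangle_t=0$. From (II) and \eqref{bounded},
$$c_0MY^{-3}\le c_3\,(M4^{-k}+mk)$$
for a constant $c_3$. Choose $k\ll\log Y$ with
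$c_34^{-k}\le\frac12c_0Y^{-3}$. Then
$$m\gg\frac M{Y^3\log Y}.$$
This holds at every point of $\Sigma(Y)$, and by (I) the multiplicities
$m$ add up to at most $M\h(P)$.
\end{proof}

\section{The Function Field Case}\label{FFcase}

\subsection{Galois orbits}

All the conjugates over $K$ of a torsion value are torsion values of the
same order. Theorem~\ref{count} therefore limits the number of small
Galois orbits.

\begin{theorem}\label{orbits}
Suppose that $P\in E(K(C))$ is free, and let $X\ge2$ and $d\ge2$.
\begin{itemize}
\item[(i)] The torsion values of order at most $X$ form
$O(X(\log X)^{4/3})$ Galois orbits.
\item[(ii)] For all but $O(X/(\log X)^2)$ of the integers $n\le X$, every
torsion value of order $n$ has degree at least $n^2/(\log n)^3$.
\item[(iii)] Every torsion value of order $n\ge2$ has degree
$\gg n^{3/2}/(\log n)^2$.
\item[(iv)] There are $O(d^{3/2}(\log d)^2)$ torsion values of degree at
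most $d$.
\end{itemize}
\end{theorem}

\begin{proof}
Outside a fixed finite set, the torsion values of order $n$ are poles of
$x(nP)$, which has degree $O(n^2)$. So there are $O(N^3)$ torsion values
of order at most $2N$.

Let $R(N,d)$ be the number of orbits of order at least $N$ and size at
most $d$. By Theorem~\ref{count}, the number of these with size in
$[d/2,d]$ is $O(d^2N^{-3}(\log d)^4)$. Adding over dyadic ranges of sizes,
\begin{equation}\label{R}
R(N,d)\ll\frac{d^2(\log d)^4}{N^3}.
\end{equation}
In what follows $N$ is large.

For (i), the number of orbits of order in $[N,2N]$ is at most
$R(N,d)+O(N^3/d)$. With $d=N^2/(\log N)^{4/3}$ this is
$O(N(\log N)^{4/3})$. Now add over dyadic ranges of $N$.

For (ii), each exceptional $n\in[N,2N]$ supplies its own orbit of size at
most $4N^2/(\log N)^3$. By \eqref{R} there are $O(N/(\log N)^2)$ such $n$,
and again it suffices to add over dyadic ranges.

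For (iii), a torsion value of order $n$ and degree $d\le n^2$ gives
$1\le R(n,2d)\ll d^2(\log n)^4/n^3$.

For (iv), the number in question is $O(N^3+(d/N)^3(\log d)^4)$ for any
$N\ge1$. Take $N^3=d^{3/2}(\log d)^2$.
\end{proof}

\begin{remark}
The multiples of $P$ are tangent to the zero section above only finitely
many points of $C$, and with bounded multiplicity \cite{cdmz,uu}. It
follows that there are $\gg n^2$ torsion values of each large order $n$.
They have degree $O(n^2)$, so the number in (iv) is $\gg d^{3/2}$ for
large $d$.
\end{remark}

\subsection{Free points}

An index formula of Ulmer and Urz\'ua shows that on many curves every point
of infinite order is free.

\begin{proposition}\label{criterion}
Let $E/K(C)$ be non-isotrivial, with $a$ additive fibres and minimal
discriminant of degree $12\chi$. Let $g_C$ be the genus of $C$. If
$$\chi>2g_C-2+a,$$
then every point $P\in E(K(C))$ of infinite order is free.
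\end{proposition}

\begin{proof}
Embed $K$ in $\CC$. Ulmer and Urz\'ua \cite[\S\S1, 4]{uu} attach to each
$t\in C(\CC)$ an integer $I(P,t)\ge0$, the order of contact of $P$ with
the Betti foliation, and prove that
$$\sum_{t\in C(\CC)}\bigl(I(P,t)-1\bigr)=2g_C-2-\chi.$$
At a smooth fibre $I(P,t)\ge1$. The same holds at a multiplicative fibre
when $P_t$ lies in the closure of the torsion subgroup of that fibre. So
if $P$ is not free, only the additive fibres contribute negative terms,
and the sum is at least $-a$.
\end{proof}

\begin{proof}[\sc Proof of Theorem~\ref{mainQt}]
Here $g_C=0$, $a\le2$ and $\chi\ge1$, so $P$ is free by
Proposition~\ref{criterion}. Apart from the finitely many factors of the
discriminant, the primitive irreducible factors of $B_n$ are the minimal
polynomials of the torsion values $t\ne\infty$ of order $n$. The result
follows from Theorem~\ref{orbits}.
\end{proof}

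\subsection{Explicit examples}

The two curves of Example~\ref{two} have discriminants
$$t^7(t+1)^2(1+t-18t^2-43t^3)\quad\text{and}\quad
t^{10}(t+1)^2(1+t^2-18t^3-27t^4-16t^5).$$
In each case the last factor is squarefree, as reduction modulo $3$ shows,
and $c_4$ does not vanish at $t=0$ or $t=-1$. Only the fibre at infinity
can be additive, so Theorem~\ref{mainQt} applies.

\begin{example}
One of the points studied in \cite{mz} is $P=[2,\sqrt{2(2-t)}]$ on the
Legendre curve $y^2=x(x-1)(x-t)$. At $t=1$, the function
$(y+x-1)/(y-x+1)$ identifies the smooth part of the fibre with
$\mathbb G_m$, and sends $P$ to the unit $3+2\sqrt2$. Hence $P$ is free
and Theorem~\ref{orbits} applies. The place $v_0$ is necessarily
archimedean here.
\end{example}

\begin{example}\label{cm}
Some hypothesis on the curve is needed. Put $T=t^3-t$ and consider
$$E:y^2=x^3-T^2x\ \mbox{ with }\ P=[tT,T^2].$$
The torsion values are the $x$-coordinates of the torsion points of order
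greater than $2$ on $y^2=x^3-x$. For a prime $p\equiv1\pmod4$, the kernels
of the two Gaussian primes above $p$ give a factor of $B_p$ of degree
$p-1$. So parts (ii) and (iii) of Theorem~\ref{mainQt} fail for this
isotrivial curve.
\end{example}

\section{The rational case}\label{Ratcase}

Theorem~\ref{mainQ} comes from specializing Example~\ref{cm} and using the
primes $p\equiv3\pmod4$. The conjecture assumed is the following one, from
\cite{ss}.

\begin{hypothesis}
Let $f_1,\dots,f_r\in\ZZ[s]$ be non-constant irreducible polynomials with
positive leading coefficients, and suppose that no prime divides
$f_1(s)\cdots f_r(s)$ for all integers $s$. Then $f_1(s),\dots,f_r(s)$ are
simultaneously prime for infinitely many positive integers $s$.
\end{hypothesis}

\subsection{Congruent number curves}

For odd $n$, let $\psi_n\in\ZZ[x]$ be the $n$th division polynomial of
$y^2=x^3-x$. It has leading coefficient $n$, and multiplication by $n$
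acts on $x$-coordinates by $\phi_n/\psi_n^2$ with $\phi_n\in\ZZ[x]$.
Modulo an odd prime, the roots of $\psi_n$ are the $x$-coordinates of the
non-zero $n$-torsion points, and none of them is a root of $\phi_n$ or of
$x^3-x$. Moreover
\begin{equation}\label{unit}
\psi_n(0)=\pm1.
\end{equation}
This follows by induction from $\psi_1=1$, $\psi_3(0)=-1$ and the
recurrence $\psi_{2m+1}=\psi_{m+2}\psi_m^3-\psi_{m-1}\psi_{m+1}^3$, since
the division polynomials of even index vanish at $[0,0]$. The next lemma
is classical and goes back to Eisenstein.

\begin{lemma}\label{eis}
If $p\equiv3\pmod4$ is prime, then $\psi_p$ and $\psi_{p^2}/\psi_p$ are
irreducible elements of $\ZZ[x]$.
\end{lemma}

\begin{proof}
By \eqref{unit} and Gauss's lemma, both lie in $\ZZ[x]$, with leading
coefficient $p$ and constant term $\pm1$. The curve is supersingular at
$p$, so neither has a root in $\overline{\mathbb F}_p$. Both are therefore
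constant modulo $p$. Apply Eisenstein's criterion to the reversed
polynomials.
\end{proof}

\begin{proof}[\sc Proof of Theorem~\ref{mainQ}]
Let $s\ge1$ and $x_0=8s+4$, and write $x_0^3-x_0=Nw^2$ with $N$
squarefree. Then $N$ is odd. The equation
$$E_N:y^2=x^3-N^2x$$
has discriminant $64N^6$, which is free of twelfth powers, so it is
minimal. The integral point $P=[Nx_0,N^2w]$ has infinite order, because
the rational torsion of $E_N$ is killed by $2$. For odd $n$,
$$x(nP)=\frac{N\phi_n(x_0)}{\psi_n(x_0)^2}.$$
The integer $\psi_n(x_0)$ is odd by \eqref{unit}, and so it is coprime to
$N\phi_n(x_0)$ by the remarks above. Hence $B_n=|\psi_n(x_0)|$ and
$B_1=1$.

Let $p_1,\dots,p_r$ be distinct primes congruent to $3$ modulo $4$. The
polynomials $\psi_{p_i}(8s+4)$ are irreducible over $\QQ$ by
Lemma~\ref{eis}. For any prime $l$ there is an $s$ with $l\mid8s+4$, and
then by \eqref{unit} none of their values is divisible by $l$.
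Hypothesis~H thus provides infinitely many $s$ for which
$B_{p_1},\dots,B_{p_r}$ are all prime. As $r$ is arbitrary, the uniform
primality conjecture fails.

Finally, let $p\equiv3\pmod4$ be any prime. The point $pP$ is magnified,
and it generates the sequence $B'_n=B_{pn}$. So
$B'_p/B'_1=|(\psi_{p^2}/\psi_p)(8s+4)|$. By the same reasoning this is
prime for infinitely many $s$, and the index $p$ can be taken arbitrarily
large.
\end{proof}

\begin{remark}
Over $\QQ(t)$ the last step needs no hypothesis. In Example~\ref{cm} one
has $B_n=\psi_n(t)/n$ for odd $n$, so the magnified point $pP$ gives an
irreducible term $B'_p/B'_1$ for every prime $p\equiv3\pmod4$. The uniform
bound on the index over $\QQ(t)$ stated in \cite{eims} should therefore be
read with the index $n=k$ excluded when the isogeny is multiplication by a
prime $k$. This is the case $n\mid k$ which is set aside in the argument
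given there.
\end{remark}

\subsection{Comparison with the heuristic argument}

Nothing above depends on this closing comment, which is only heuristic.
The Prime Number Theorem suggests that $B_n/B_1$ is prime with probability
about $1/(n^2\h(P))$. Under suitable Diophantine assumptions, this bounds
the \emph{expected} number of prime terms uniformly \cite{eims}. It does
not bound the maximum over all curves. In the family just used, the chance
that $r$ prescribed terms are all prime is of order $(\log s)^{-r}$, and
the sum of this quantity over $s$ diverges for every $r$.

\end{document}
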